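\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathsf{E}}
\newcommand{\T}{\mathcal{T}_\E}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\EE}{\mathcal{E}^2}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Sz}{Sz}
\DeclareMathOperator{\Wr}{Wr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ca}{Cap}
\DeclareMathOperator{\cvh}{cvh}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

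\title{\bf SOLITON RESOLUTION FOR THE TODA LATTICE\\ ON PARREAU--WIDOM BACKGROUNDS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quote}
{\bf Abstract.}
We determine the long-time behaviour of the Toda lattice, and of every flow in its hierarchy, for perturbations of almost periodic solutions with possibly infinitely many spectral gaps. The essential spectrum may be any Parreau--Widom set for which the direct Cauchy theorem holds, and the initial data may be any element of the two-sided Szeg\H{o} class. No rate of decay is assumed, and both embedded singular spectrum and infinitely many eigenvalues are allowed. Uniformly on the lattice, the solution approaches a superposition of solitons on an almost periodic wave whose phase is an explicit function of $n/t$.
\end{quote}

\section{Introduction}

This paper is about the behaviour as $t\to\infty$ of bounded solutions of the Toda lattice
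\begin{equation}\label{toda}
\dot a_n=a_n(b_{n+1}-b_n),\qquad \dot b_n=2(a_n^2-a_{n-1}^2),\qquad n\in\Z,
\end{equation}
where $a_n>0$ and $b_n\in\R$. In terms of the Jacobi matrix
\[
(J\psi)(n)=a_{n-1}\psi(n-1)+b_n\psi(n)+a_n\psi(n+1),
\]
the system \eqref{toda} is the case $p(z)=z$ of the Lax equation
\begin{equation}\label{lax}
\dot J=[P,J],\qquad P=p(J)_+-p(J)_-.
\end{equation}
Here the subscripts denote the strictly upper and lower triangular parts. We fix an arbitrary non-constant real polynomial $p$, and thereby cover the whole Toda hierarchy. For bounded initial data $J$, equation \eqref{lax} has a unique global solution $J(t)$, which is unitarily equivalent to $J$ \cite[Chap.~12]{Te}.

A rapidly decaying perturbation of the constant solution breaks up into solitons and a dispersing tail \cite{Ka,KrT1}. Kamvissis and Teschl \cite{KaT} found that something else happens on a periodic or finite gap background: the solution does not return to the background. Along each ray $n=vt$ it approaches an isospectral solution whose phase depends on $v$. Kr\"uger and Teschl \cite{KrT2} added finitely many solitons to this picture. These papers use nonlinear steepest descent \cite{DZ} on a compact Riemann surface. They need finitely many gaps, and they need moment conditions on the perturbation.

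Almost periodic backgrounds typically have infinitely many gaps. The unperturbed theory is well developed. Suppose that $\E\subset\R$ is a Parreau--Widom set and that the direct Cauchy theorem holds on its complement (see Section~\ref{s2}). This is so for all homogeneous sets, among which are Cantor sets of positive measure. Let $\T$ be the set of Jacobi matrices that have spectrum $\E$ and are reflectionless on $\E$. Sodin and Yuditskii \cite{SY} proved that $\T$ is a torus of almost periodic matrices, and the Toda flows are linear on it \cite{ViY}. For homogeneous sets there is also a stationary scattering theory, due to Volberg and Yuditskii \cite{VY}. To our knowledge, however, the long-time problem has remained open for these backgrounds, even when just one coefficient is perturbed.

We solve this problem for the two-sided Szeg\H{o} class $\Sz(\E)$, defined in Section~\ref{s3}. It contains all finitely supported perturbations of elements of $\T$ \cite{C1,C2}, and all $\ell^1$ perturbations when $\E$ has finitely many gaps \cite{FS}. Every $J\in\Sz(\E)$ is asymptotic to elements of $\T$ as $n\to\pm\infty$ \cite{PY,C2}. These two elements may differ, and no rate of convergence is imposed.

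Some notation is needed for the statement; details follow in Sections \ref{s2}--\ref{s4}. Let $\Om=\ol\C\setminus\E$, and let $g$ be the Green's function of $\Om$ with pole at $\infty$. Let $h$ be the harmonic function in $\C\setminus\E$ that vanishes on $\E$ and for which $h-\re p$ is bounded. We write $B$ and $\Psi$ for the multivalued analytic functions with $|B|=e^{-g}$ and $|\Psi|=e^{h}$. A multivalued function $F$ with single-valued modulus has a character $\chi(F)$, which lies in the dual group $\Gamma^*$ of $\pi_1(\Om)$. The \emph{velocity} is
\begin{equation}\label{vel}
V=-h/g .
\end{equation}
It is defined directly on $\R\setminus\E$, and as a nontangential limit a.e.\ on $\E$.

To $J\in\Sz(\E)$ we attach the character $\chi(J)$ of its right Jost solution, its eigenvalues $x_k\in\R\setminus\E$ with their norming constants $\gamma_k>0$, and the modulus $|T|$ of its transmission coefficient. For $v\in[-\infty,\infty]$, let $\delta_v$ be the outer function with $\delta_v(\infty)>0$ and
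\begin{equation}\label{delta}
|\delta_v(x)|=\begin{cases}|T(x)|,& x\in\E,\ V(x)>v,\\ 1,& x\in\E,\ V(x)\le v.\end{cases}
\end{equation}
Let $\D$ be the compact metrizable space of pairs $d=(\alpha,\rho)$, where $\alpha\in\Gamma^*$ and $\rho=\{\rho_k\}$ has one entry $\rho_k\in[0,\infty]$ for each eigenvalue. We define $d(n,t;v)\in\D$ by
\begin{equation}\label{data}
\alpha=\frac{\chi(J)\,\chi(\delta_v)}{\chi(B^n\Psi^{-t})},\qquad
\rho_k=\frac{\gamma_k\,e^{-2ng(x_k)-2th(x_k)}}{|\delta_v(x_k)|^{2}}.
\end{equation}

It remains to describe the profile. For $d\in\D$, let $K_d$ have the largest positive value at $\infty$ among the Smirnov class functions $F$ of character $\alpha$ with
\begin{equation}\label{norm}
\|F\|_d^2:=\frac1{4\pi}\int_\E\bigl(|F(x+i0)|^2+|F(x-i0)|^2\bigr)dx+\sum_k\rho_k|F(x_k)|^2\le1 .
\end{equation}
We use the convention $\infty\cdot0=0$. Set $Sd=\bigl(\alpha/\chi(B),\{\rho_ke^{-2g(x_k)}\}\bigr)$, and define $\A(d)$ and $\B(d)$ by
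\begin{equation}\label{AB}
\frac{B(z)K_{Sd}(z)}{K_d(z)}=\frac{\A(d)}{z}+\frac{\A(d)\B(d)}{z^2}+O(z^{-3}),\qquad z\to\infty.
\end{equation}
For $\rho=0$, this is the Sodin--Yuditskii parametrization of $\T$.

\begin{theorem}\label{main}
Let $\E$ be a Parreau--Widom set for which the direct Cauchy theorem holds, and let $J\in\Sz(\E)$. Put $d_{n,t}=d(n,t;n/t)$. Then the solution of \eqref{lax} satisfies
\begin{equation}\label{mainlim}
\sup_{n\in\Z}\Bigl(\bigl|a_n(t)-\A(d_{n,t})\bigr|+\bigl|b_{n+1}(t)-\B(d_{n,t})\bigr|\Bigr)\longrightarrow0\quad\text{as }t\to\infty .
\end{equation}
\end{theorem}

The second result spells out what is seen along a ray. Each eigenvalue $x_k$ gives a soliton of velocity $V(x_k)$, and along all other rays the solution approaches an orbit on $\T$. We write $B_y$ for the Blaschke factor of $\Om$ with zero at $y$.

\begin{theorem}\label{rays}
Under the same hypotheses, let $t_j\to\infty$ and $n_j/t_j\to v\in[-\infty,\infty]$.
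\begin{itemize}
\item[(a)] Suppose that $d_{n_j,t_j}\to(\alpha,\rho)$, as is always true along a subsequence. Then the shifted matrices $\{a_{n_j+m}(t_j),b_{n_j+m}(t_j)\}_{m\in\Z}$ converge strongly to a matrix $J'$ that is reflectionless and purely absolutely continuous on $\E$. Its spectrum is
\[
\sigma(J')=\E\cup\{x_k:0<\rho_k<\infty\},
\]
and each of these eigenvalues has $V(x_k)=v$.
\item[(b)] Suppose that $V(x_k)\ne v$ for all $k$. Let $J^v$ be the unique element of $\T$ with
\begin{equation}\label{phase}
\chi(J^v)=\chi(J)\,\chi(\delta_v)\big/\chi(\Pi_v),\qquad \Pi_v=\prod_{V(x_k)>v}B_{x_k},
\end{equation}
and let $\{a^v_n(t),b^v_n(t)\}$ be its evolution under \eqref{lax}. Then
\[
|a_{n_j}(t_j)-a^v_{n_j}(t_j)|+|b_{n_j}(t_j)-b^v_{n_j}(t_j)|\to0 .
\]
\end{itemize}
\end{theorem}

For finite gap sets, \eqref{phase} is the phase law of \cite{KaT,KrT2}. Even there the theorems go further, since they need no moment conditions and are uniform across the transition regions. On the other hand, we obtain no rate of convergence, whereas those papers give error terms for the data they cover.

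The proof identifies limit points by means of their characters, as was done for the shift in \cite{CSZ,C2}. It rests on three statements.
\begin{itemize}
\item[(1)] The map $d\mapsto K_d$ is continuous, and $K_d(\infty)>0$ (Proposition~\ref{cont}).
\item[(2)] The normalized Jost solution $\phi_+(n,t)$ satisfies (Proposition~\ref{jost})
\begin{equation}\label{recover}
\frac{B\,\phi_+(n+1,t)}{\phi_+(n,t)}=\frac{a_n(t)}z+\frac{a_n(t)b_{n+1}(t)}{z^2}+O(z^{-3}).
\end{equation}
\item[(3)] Let $t_j\to\infty$, let $n_j/t_j$ and $v_j$ have the same limit, and let $d(n_j,t_j;v_j)\to d$. Then $\delta_{v_j}\phi_+(n_j,t_j)\to K_d$ locally uniformly (Theorem~\ref{limit}).
\end{itemize}

\begin{proof}[Proof of Theorem \ref{main}]
If \eqref{mainlim} fails, the expression under the supremum stays above a positive number along some $(n_j,t_j)$ with $t_j\to\infty$. We may assume that $v_j=n_j/t_j$ converges in $[-\infty,\infty]$ and that $d_{n_j,t_j}\to d$. Then
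\[
d(n_j+1,t_j;v_j)=Sd_{n_j,t_j}\to Sd .
\]
By (3), the left side of \eqref{recover} at $(n_j,t_j)$ tends to $BK_{Sd}/K_d$, uniformly near $\infty$. Hence $a_{n_j}(t_j)\to\A(d)$ and $b_{n_j+1}(t_j)\to\B(d)$. By (1), the functions $\A$ and $\B$ are continuous, and we have a contradiction.
\end{proof}

Most of the work lies in (3). The function $\delta_v$ is familiar from \cite{DZ,KaT}, but we do not deform any contours. Instead we show that a conservation law bounds the Jost solutions in a Hardy space, and that the reflected waves tend to zero weakly. Weak convergence suffices, because the limiting boundary relation is linear and its solution is determined by the direct Cauchy theorem.

\section{Parreau--Widom sets and an extremal problem}\label{s2}

Let $\E\subset\R$ be compact and regular for the Dirichlet problem, with equilibrium measure $\omega$. It is a \emph{Parreau--Widom set} if $\sum_jg(c_j)<\infty$, where the $c_j$ are the critical points of $g$. In that case $d\omega=\omega'(x)dx$, with $\omega'>0$ a.e.\ on $\E$. We refer to \cite{SY,Ha,C1} for the background that follows.

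A multivalued meromorphic function on $\Om$ with single-valued modulus is called \emph{character automorphic}. We specify it by a branch on the simply connected set $\ol\C\setminus\cvh(\E)$, where $\cvh$ is the convex hull. Boundary values $F(x\pm i0)$ refer to this branch. Values and residues in a gap refer to its continuation from the upper half-plane. We call $F$ \emph{real} if the branch satisfies $F(\bar z)=\ol{F(z)}$.

The Hardy classes $H^q$, the Smirnov class $N^+$, outer functions and locally uniform convergence are defined by lifting to the unit disc. Under this lifting, normalized Lebesgue measure on the circle corresponds to $\omega/2$ on each side of $\E$. For $y\in\R\setminus\E$, the real function $B_y$ is fixed by $|B_y|=e^{-g(\cdot,y)}$ and $B_y(\infty)>0$. The function $B$ is real with $B(z)\sim\ca(\E)/z$ at $\infty$.

\begin{definition}
The \emph{direct Cauchy theorem} holds if
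\begin{equation}\label{dct}
\frac1{2\pi i}\int_\E\bigl(F(x-i0)-F(x+i0)\bigr)dx=\lim_{z\to\infty}zF(z)
\end{equation}
for every single-valued $F\in N^+$ that vanishes at $\infty$ and has boundary values in $L^1(\E,dx)$.
\end{definition}

From now on, $\E$ is a Parreau--Widom set with this property. We use three known results.
\begin{itemize}
\item[(A)] (Sodin--Yuditskii \cite[Thm.~D]{SY}.) Let $m$ be single-valued and meromorphic in $\Om$, with $\im m(z)/\im z>0$ for nonreal $z$. If its poles $y$ satisfy $\sum g(y)<\infty$, then $m$ is an outer function times a quotient of Blaschke products.
\item[(B)] (Widom \cite{Wi}.) For all $\alpha\in\Gamma^*$ and $y\in\Om$, there is $w\in H^\infty$ with character $\alpha$ and $w(y)\ne0$.
\item[(C)] (Hayashi; see \cite[Chap.~IX]{Ha} or \cite{CSYZ}.) The direct Cauchy theorem implies that
\[
\sup\{|w(\infty)|:\ w\in H^\infty,\ \|w\|_\infty\le1,\ \chi(w)=\alpha\}\to1\quad\text{as }\alpha\to1 .
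\]
\end{itemize}

Put $\Phi(z)=\int(z-x)^{-1}d\omega(x)$. Then $\Phi(x+i0)=-i\pi\omega'(x)$ a.e.\ on $\E$. By (A) we have $\Phi=Q^2B\prod_jB_{c_j}$, where $Q$ is outer and $|Q|^2=\pi\omega'$ on $\E$. The substitution $F\mapsto F\Phi^{-1}\prod_jB_{c_j}$ turns \eqref{dct} into the form of the direct Cauchy theorem used in \cite{Ha,C2}.

Let $\EE$ be the set of character automorphic $F\in N^+$ with boundary values in $L^2(\E,dx)$. Equivalently, $F/Q\in H^2$, and the two norms are proportional. So a bounded sequence in $\EE$ has a locally uniformly convergent subsequence, and the norm is lower semicontinuous under such convergence.

Now let $\{x_k\}\subset\R\setminus\E$ be distinct points with $\sum_kg(x_k)<\infty$. Put
\[
\beta_N=\prod_{k>N}B_{x_k},\qquad \beta=\beta_0 .
\]
Then $\beta_N\to1$ locally uniformly, and so $\chi(\beta_N)\to1$. For $d=(\alpha,\rho)\in\D$, let $\HH_d$ be the Hilbert space of $F\in\EE$ with character $\alpha$ and $\|F\|_d<\infty$. By (B), it contains a function $Q\beta w$ that is nonzero at $\infty$. Hence the extremal function $K_d$ exists and is unique. It is the normalized reproducing kernel at $\infty$. Kernels with point masses of this kind were used by Peherstorfer and Yuditskii \cite{PY}, and the next statement is in the spirit of their work.

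\begin{proposition}\label{cont}
We have $K_d(\infty)>0$. If $d_j\to d$ in $\D$, then $K_{d_j}\to K_d$ locally uniformly.
\end{proposition}

\begin{proof}
Positivity was just noted. Write $d_j=(\alpha_j,\rho^j)$. By (C), there are $w_{N,j}\in H^\infty$ of character $\alpha_j/(\alpha\chi(\beta_N))$ with $\|w_{N,j}\|_\infty\le1$, $w_{N,j}(\infty)>0$ and
\[
\lim_{N\to\infty}\liminf_{j\to\infty}w_{N,j}(\infty)=1 .
\]
The function
\begin{equation}\label{trial}
F_{N,j}=K_d\,\beta_N\,w_{N,j}
\end{equation}
has character $\alpha_j$. It vanishes at $x_k$ if $k>N$ or if $\rho_k=\infty$. For the finitely many remaining $k$, we have $\rho^j_k\to\rho_k<\infty$. Thus $\limsup_j\|F_{N,j}\|_{d_j}\le1$. Letting $N\to\infty$ gives $\liminf_jK_{d_j}(\infty)\ge K_d(\infty)$.

Any limit point $F$ of $\{K_{d_j}\}$ therefore has $F(\infty)\ge K_d(\infty)$, and it has character $\alpha$. By Fatou's lemma, $\|F\|_d\le1$. Uniqueness gives $F=K_d$.
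\end{proof}

The following criterion is a reflectionless form of the Marchenko equation. It is how we recognize $K_d$.

\begin{proposition}\label{march}
Let $d=(\alpha,\rho)\in\D$. Let $U$ and $Y$ be real character automorphic functions with $U\in N^+$, $\beta Y\in N^+$, $\chi(U)=\alpha$ and $U(\infty)>0$. Assume that
\begin{itemize}
\item[(i)] $U(z)Y(z)=\int(z-x)^{-1}d\nu(x)$ for a compactly supported probability measure $\nu$ on $\R$;
\item[(ii)] $\ol{U(x+i0)}=2i\,Y(x+i0)$ for a.e.\ $x\in\E$;
\item[(iii)] $U(x_k)=0$ if $\rho_k=\infty$, and $\Res_{x_k}Y=\rho_k\ol{U(x_k)}$ if $\rho_k<\infty$.
\end{itemize}
Then $U=K_d$, and
\begin{equation}\label{nu}
d\nu=\frac1{2\pi}|K_d(x+i0)|^2\,\mathbf 1_\E(x)\,dx+\sum_{k:\,\rho_k<\infty}\rho_k|K_d(x_k)|^2\,d\theta_{x_k},
\end{equation}
where $\theta_{x}$ is the unit mass at $x$.
\end{proposition}

\begin{proof}
By (i) and (ii), the density of $\nu$ on $\E$ is $-\pi^{-1}\im(UY)=|U|^2/2\pi$. By (iii), $\nu(\{x_k\})=\rho_k|U(x_k)|^2$ whenever $\rho_k<\infty$. Therefore
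\begin{equation}\label{U1}
\|U\|_d^2\le\nu(\R)=1 .
\end{equation}

Let $F\in\HH_d$ vanish at $x_k$ for all $k>N$. Then $FY$ is single-valued, and $zF(z)Y(z)\to F(\infty)/U(\infty)$ as $z\to\infty$. Its only possible poles are simple ones at those $x_k$ with $k\le N$ and $\rho_k<\infty$. Its residues there are $\rho_kF(x_k)\ol{U(x_k)}$.

Subtract these principal parts from $FY$. The result is holomorphic in $\Om$, and its product with $\beta/\beta_N$ lies in $N^+$. So it lies in $N^+$ itself. By (ii) and reality,
\[
(FY)(x\pm i0)=\pm\frac1{2i}\,(F\ol U)(x\pm i0),
\]
and these boundary values are integrable. The principal parts have no jump across $\E$. Hence \eqref{dct} becomes
\begin{equation}\label{repr}
\langle F,U\rangle_d=F(\infty)/U(\infty).
\end{equation}

Apply this to the functions \eqref{trial}, formed with $d_j=d$. They have norm at most $1$, and their values at $\infty$ tend to $K_d(\infty)$ as $N\to\infty$. So $K_d(\infty)\le U(\infty)\|U\|_d$. Together with \eqref{U1} and the extremal property of $K_d$, this forces $U=K_d$. Equality then holds in \eqref{U1}, which gives \eqref{nu}.
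\end{proof}

\section{The Szeg\H{o} class and its Jost solutions}\label{s3}

Given $J$, let $J^+$ and $J^-$ be its restrictions to $n\ge1$ and $n\le0$. Let $d\mu_\pm=f_\pm\,dx+d\mu_{\pm,\mathrm s}$ be their spectral measures at the sites $1$ and $0$, respectively. Put $m_\pm(z)=\int(x-z)^{-1}d\mu_\pm(x)$.

\begin{definition}
A bounded two-sided Jacobi matrix belongs to $\Sz(\E)$ if both $\mu_+$ and $\mu_-$ have essential support $\E$ and satisfy
\[
\int_\E\log f_\pm\,d\omega>-\infty,\qquad\sum_{y\in\sigma(J^\pm)\setminus\E}g(y)<\infty .
\]
\end{definition}

In other words, both halves of $J$ lie in the Szeg\H{o} class of \cite{C2}. As in that paper, the \emph{Jost function} $u_\pm$ is the product of the $B_y$ over $y\in\sigma(J^\pm)\setminus\E$, multiplied by the outer function that has modulus $(\pi f_\pm)^{-1/2}$ and is positive at $\infty$. We set $\chi(J)=\chi(u_+)$. Two facts about $\T$ will be used in the proof of Theorem~\ref{rays}(b). The first is that $\T\subset\Sz(\E)$ \cite[Sect.~2]{C2}. The second is that $J\mapsto\chi(J)$ maps $\T$ bijectively onto $\Gamma^*$ (\cite{SY}; see \cite[Thm.~3.1]{C2} for this normalization).

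Fix $J\in\Sz(\E)$. The \emph{Jost solutions} $\psi_\pm(n,t)=\psi_\pm(n,t;z)$ solve
\begin{equation}\label{system}
J(t)\psi=z\psi,\qquad\dot\psi=P(t)\psi,
\end{equation}
with the initial values
\begin{equation}\label{init}
\begin{aligned}
\psi_+(0,0)&=u_+/a_0,&\qquad\psi_+(1,0)&=-m_+u_+,\\
\psi_-(1,0)&=u_-/a_0,&\qquad\psi_-(0,0)&=-m_-u_- .
\end{aligned}
\end{equation}
By (A), the four functions in \eqref{init} lie in $N^+$. Neither solution is trivial at any $z\in\C\setminus\E$, because the zeros of $u_\pm$ cancel the poles of $m_\pm$ exactly.

We recall three standard properties of \eqref{system} from \cite[Chap.~12]{Te}. First, the values of a solution are linear combinations of its two initial values, with coefficients that are entire in $z$ and real for real $z$. Second, the Wronskian
\[
\Wr(\psi,\tilde\psi)=a_n\bigl(\psi(n)\tilde\psi(n+1)-\psi(n+1)\tilde\psi(n)\bigr)
\]
of two solutions is independent of $n$ and $t$. Third, square summability near $\pm\infty$ persists in time. With $W=\Wr(\psi_+,\psi_-)$, it follows that
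\begin{equation}\label{green}
G_n(t;z):=\bigl\langle e_n,(J(t)-z)^{-1}e_n\bigr\rangle=-\frac{\psi_+(n,t)\psi_-(n,t)}{W},
\end{equation}
where $\{e_n\}$ is the standard basis of $\ell^2(\Z)$.

Let $\{x_k\}$ be the eigenvalues of $J$ in $\R\setminus\E$. Their norming constants are defined by
\[
\gamma_k^{-1}=\sum_n|\psi_+(n,t;x_k)|^2 .
\]
The sum does not depend on $t$, since $P$ is skew-symmetric. On $\E$ we put
\[
|T|^2=\frac4{|W|^2}=\frac{4a_0^2\,\im m_+\,\im m_-}{|1-a_0^2m_+m_-|^2}.
\]

\begin{lemma}\label{scat}
We have $\sum_kg(x_k)<\infty$ and $W=2\beta/\tau$, where $\tau$ is the outer function with modulus $|T|$ and $\tau(\infty)>0$. Moreover, there are functions $r_\pm$ on $\E$ with $|r_\pm|^2=1-|T|^2$ such that, at $z=x+i0$ for a.e.\ $x\in\E$ and for all $n$ and $t$,
\begin{equation}\label{rel}
\ol{\psi_\pm}=\frac{2i}{W}\,\psi_\mp-r_\pm\psi_\pm .
\end{equation}
\end{lemma}

\begin{proof}
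The function $W=a_0^{-1}u_+u_-(1-a_0^2m_+m_-)$ lies in $N^+$ and is positive at $\infty$. Its zeros are the $x_k$, and they are simple by \eqref{green}. This gives the Blaschke condition. So (A) applies to $G_0(0;\cdot)$ as well as to $m_-$. The identity
\[
W=\frac{u_+u_-m_-}{a_0\,G_0(0;\cdot)}
\]
then shows that $W$ has no singular inner factor. This proves the factorization.

Since $|u_\pm|^2\im m_\pm=1$ at $x+i0$, we have $\Wr(\ol{\psi_\pm},\psi_\pm)=\mp2i$. The conjugates $\ol{\psi_\pm}$ also solve \eqref{system}, so we may expand them in the basis $\psi_+,\psi_-$. Taking the Wronskian with $\psi_\pm$ identifies the first coefficient in \eqref{rel}. Computing $\Wr(\ol\psi,\psi)$ for $\psi=(2i/W)\psi_\mp=\ol{\psi_\pm}+r_\pm\psi_\pm$ gives $|T|^2=1-|r_\pm|^2$.
\end{proof}

In particular, $|T|\le1$ and $\log|T|\in L^1(\omega)$, so \eqref{delta} makes sense. We choose the branch of $\Psi$ for which $\log\Psi-p$ is real and holomorphic on $\ol\C\setminus\cvh(\E)$. The \emph{normalized Jost solutions} $\phi_\pm$ are defined by
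\begin{equation}\label{phi}
\psi_+=\eps\,\phi_+,\qquad\psi_-=B\eps^{-1}\phi_-,\qquad\text{where }\ \eps=\eps(n,t)=B^n\Psi^{-t}.
\end{equation}
Note that $|\eps|=e^{-ng-th}$, which equals $1$ on $\E$.

\begin{proposition}\label{jost}
The functions $\phi_\pm(n,t)$ are real, belong to $N^+$ and are positive at $\infty$. The character of $\phi_+(n,t)$ is $\chi(J)/\chi(\eps(n,t))$, and \eqref{recover} holds. Furthermore, for all $n$ and $t$,
\begin{equation}\label{bound}
\int_\E|\tau\phi_\pm(n,t)|^2\,dx\le4\pi,\qquad\ca(\E)\,\phi_+(n,t;\infty)\,\phi_-(n,t;\infty)=W(\infty).
\end{equation}
\end{proposition}

\begin{proof}
For $|z|>\|J\|$, the solutions $\psi_\pm(n,t)$ do not vanish. The quotient $\psi_+(n+1,t)/\psi_+(n,t)$ is $-a_n(t)$ times the $m$-function of $J(t)$ restricted to $\{n+1,n+2,\dots\}$. This gives \eqref{recover}. In the same way, $\psi_-(n-1,t)/\psi_-(n,t)\sim a_{n-1}(t)/z$.

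Let $p(J)_0$ be the diagonal part of $p(J)$. On solutions of $J\psi=z\psi$ we have
\[
P=-p(z)+p(J)_0+2p(J)_+=p(z)-p(J)_0-2p(J)_- .
\]
Hence $\partial_t\log\psi_\pm(n,t)\pm p(z)$ is real and holomorphic at $\infty$. It follows that $\phi_\pm(n,t)$ is holomorphic and positive at $\infty$.

On a bounded part of $\Om$, the functions $\eps^{\pm1}$, $B^{-1}$ and the entire coefficients mentioned above are all bounded, for fixed $n$ and $t$. Consequently,
\[
|\phi_\pm(n,t)|\le C_{n,t}\bigl(1+|\psi_\pm(0,0)|+|\psi_\pm(1,0)|\bigr)\quad\text{on }\Om ,
\]
and so $\phi_\pm(n,t)\in N^+$. The entire coefficients are single-valued, so $\psi_+(n,t)$ has character $\chi(J)$. This gives the character of $\phi_+$.

By \eqref{green} and \eqref{rel}, we have $G_n=\frac i2\bigl(|\psi_\pm|^2+r_\pm\psi_\pm^2\bigr)$ at $x+i0$. Thus
\[
\im G_n\ge\tfrac12(1-|r_\pm|)|\psi_\pm|^2\ge\tfrac14|\tau\phi_\pm|^2 .
\]
Since $\int\im G_n(t;x+i0)\,dx\le\pi$, the inequality in \eqref{bound} follows. The equality follows from $G_n=-B\phi_+\phi_-/W$ and $G_n\sim-1/z$.
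\end{proof}

\section{The velocity and the reflected waves}\label{s4}

We now show that the last term in \eqref{rel} disappears in the limit, for one choice of sign or the other. The choice at $x$ is decided by comparing $V(x)$ with $n/t$.

\begin{lemma}\label{velocity}
For a.e.\ $x\in\E$, the function $-h/g$ has a finite nontangential limit $V(x)$ from the upper half-plane. Each level set $\{x\in\E:V(x)=v\}$ has measure zero.
\end{lemma}

\begin{proof}
Extend $g$ and $h$ by zero to $\E$. They are then continuous, because $\E$ is regular. Take a disc that contains $\E$, and a constant $C$ with $|h|\le Cg$ on its boundary. By the maximum principle, $|h|\le Cg$ in the whole disc. The functions $Cg\pm h$ are nonnegative there, vanish on $\E$ and are harmonic off $\E$. So they are subharmonic, and $\Delta h$ is a finite real measure on $\E$.

Up to a function holomorphic in the disc, $h':=2\partial h$ is the Cauchy transform of this measure. It therefore has finite nontangential limits a.e., and so does $\Phi=2\partial g$. For a.e.\ $x\in\E$, integration along segments gives
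\[
g(z)=\pi\omega'(x)\im z+o(|z-x|),\qquad h(z)=\re\bigl(h'(x+i0)(z-x)\bigr)+o(|z-x|)
\]
as $z\to x$ in any cone in the upper half-plane. The aperture of the cone is arbitrary and $|h|\le Cg$, so $h'(x+i0)$ must be purely imaginary. Hence $-h/g$ tends to $V(x)=-h'(x+i0)/\Phi(x+i0)$.

If $V=v$ on a set of positive measure, then $h'+v\Phi\equiv0$ by Privalov's uniqueness theorem. This is impossible, since $h'+v\Phi=p'+o(1)$ at $\infty$.
\end{proof}

By dominated convergence, $\delta_v$ and $\chi(\delta_v)$ therefore depend continuously on $v\in[-\infty,\infty]$.

\begin{lemma}\label{weak}
Let $t_j\to\infty$ and $n_j/t_j\to v\in[-\infty,\infty]$, and put $\eps_j=\eps(n_j,t_j)$. Let $\{F_j\}$ be bounded in $\EE$ and converge locally uniformly to $F$. Then the boundary values at $x+i0$ satisfy
\[
\begin{aligned}
F_j&\rightharpoonup F&&\text{weakly in }L^2(\E),\\
\eps_j^2F_j&\rightharpoonup0&&\text{weakly in }L^2(\{x\in\E:V(x)<v\}),\\
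\eps_j^{-2}F_j&\rightharpoonup0&&\text{weakly in }L^2(\{x\in\E:V(x)>v\}).
\end{aligned}
\]
\end{lemma}

\begin{proof}
We begin with the second assertion, and use Privalov's cone construction. By Lemma~\ref{velocity}, the set $\{x\in\E:V(x)<v\}$ is, up to a null set, a countable union of compact sets $K$ of the following kind. There are $\eta>\operatorname{diam}K$ and a real number $v_1<v$ such that $-h/g\le v_1$ on
\[
D=\{z:\operatorname{dist}(\re z,K)<\im z<\eta\}.
\]
The sequence $\eps_j^2F_j$ is bounded in $L^2(\E)$, so it is enough to treat one such $K$.

The set $D$ is a Jordan domain with rectifiable boundary, and $K\subset\partial D$. For large $j$ we have
\[
|\eps_j|=e^{-n_jg-t_jh}\le e^{-(n_j-v_1t_j)g}\le1\quad\text{on }D .
\]
Since $n_j-v_1t_j\to\infty$, we also have $\eps_j\to0$ pointwise in $D$.

The functions $|F_j/Q|^2$ have harmonic majorants in $\Om$ whose values at $\infty$ are bounded. By Harnack's inequality, their values at a fixed point of $D$ are bounded too. Thus $\eps_j^2F_j/Q$ is bounded in the conformally invariant Hardy space $H^2(D)$, and it tends to zero pointwise. Its boundary values therefore tend to zero weakly in $L^2(\omega_D)$, where $\omega_D$ is harmonic measure for $D$.

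By the theorem of F.~and M.~Riesz, $\omega_D$ is equivalent to Lebesgue measure on $K$. Hence $\int_K\eps_j^2F_j\,\xi\,dx\to0$ for every bounded $\xi$ supported on a set where $|Q|$ and $dx/d\omega_D$ are bounded. Such $\xi$ are dense in $L^2(K)$, and the assertion follows.

The third assertion is proved in the same way, now with $-h/g\ge v_1>v$ on $D$. For the first, apply the argument to $(F_j-F)/Q$, where $K$ is any compact subset of $\E$ and $\eta>\operatorname{diam}K$.
\end{proof}

\section{Jost asymptotics along rays}\label{s5}

\begin{theorem}\label{limit}
Let $J\in\Sz(\E)$ and $t_j\to\infty$. Suppose that $n_j/t_j\to v$ and $v_j\to v$ in $[-\infty,\infty]$, and that $d(n_j,t_j;v_j)\to d$ in $\D$. Then
\[
\delta_{v_j}\phi_+(n_j,t_j)\to K_d\quad\text{locally uniformly.}
\]
Moreover, the spectral measure of $J(t_j)$ at $e_{n_j}$ converges weakly to the measure \eqref{nu}.
\end{theorem}

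\begin{proof}
It suffices to prove this along a subsequence of any given subsequence. Write $\phi_\pm^j=\phi_\pm(n_j,t_j)$ and $d(n_j,t_j;v_j)=(\alpha_j,\rho^j)$. By Proposition~\ref{jost}, the functions $\tau\phi^j_\pm$ are bounded in $\EE$. We may thus assume that $\phi^j_\pm\to\phi^\infty_\pm$ locally uniformly, with $\tau\phi^\infty_\pm\in\EE$. We may also assume that the spectral measures converge weakly to a probability measure $\nu$. By the equality in \eqref{bound}, $\phi^\infty_\pm(\infty)>0$.

Define
\[
U_j=\delta_{v_j}\phi^j_+,\qquad Y_j=\frac{B\phi^j_-}{W\delta_{v_j}},\qquad U=\delta_v\phi^\infty_+,\qquad Y=\frac{B\phi^\infty_-}{W\delta_v}.
\]
Then $U_j\to U$ and $\beta Y_j\to\beta Y$ locally uniformly. Since $\delta_v$ and $\tau$ are outer and $W=2\beta/\tau$, both $U$ and $\beta Y$ lie in $N^+$. They are real, $U(\infty)>0$, and $\chi(U)=\lim\alpha_j=\alpha$. We now verify (i)--(iii) of Proposition~\ref{march}, which will complete the proof.

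Condition (i) is the limit of the identity
\begin{equation}\label{UY}
U_jY_j=-G_{n_j}(t_j;\cdot).
\end{equation}

For (ii), put $c=2iB/W$, so that $|c|=|T|$ on $\E$. Inserting \eqref{phi} in \eqref{rel} gives, at $x+i0$,
\begin{equation}\label{two}
\ol{\phi^j_+}=c\,\phi^j_--r_+\eps_j^2\phi^j_+,\qquad
\ol{\phi^j_-}=c\,\phi^j_+-r_-B^2\eps_j^{-2}\phi^j_- .
\end{equation}
Multiply both equations by $|T|$. They become linear relations between $\tau\phi^j_\pm$, their conjugates and $\eps_j^{\pm2}\tau\phi^j_\pm$. The coefficients are bounded and independent of $j$. So Lemma~\ref{weak} lets us pass to the weak limit in the first equation where $V<v$, and in the second where $V>v$. We obtain
\[
\ol{\phi^\infty_+}=c\,\phi^\infty_-\ \text{ a.e.\ on }\{V<v\},\qquad
\ol{\phi^\infty_-}=c\,\phi^\infty_+\ \text{ a.e.\ on }\{V>v\}.
\]
The second relation can be rewritten as $|T|^2\,\ol{\phi^\infty_+}=c\,\phi^\infty_-$. The set $\{V=v\}$ is null. By \eqref{delta}, we therefore have
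\[
|\delta_v|^2\,\ol{\phi^\infty_+}=c\,\phi^\infty_-\quad\text{a.e.\ on }\E .
\]
Dividing by $\delta_v$ gives $\ol U=2iY$, which is (ii).

For (iii), take residues in \eqref{UY}. By \eqref{data} and \eqref{phi},
\begin{equation}\label{res}
U_j(x_k)\Res_{x_k}Y_j=\gamma_k|\psi_+(n_j,t_j;x_k)|^2=\rho^j_k\,|U_j(x_k)|^2 .
\end{equation}
Thus $\Res_{x_k}Y_j=\rho^j_k\,\ol{U_j(x_k)}$ when $U_j(x_k)\neq0$. If $U_j(x_k)=0$, then both Jost solutions vanish at $(n_j,t_j;x_k)$, since they are proportional. In that case $Y_j$ is regular at $x_k$, and the formula still holds. When $\rho_k<\infty$, we simply let $j\to\infty$. When $\rho_k=\infty$, we note that the quantity in \eqref{res} is at most $1$, and this forces $U(x_k)=0$.
\end{proof}

It remains to deduce the description along rays.

\begin{proof}[Proof of Theorem \ref{rays}]
Put $v_j=n_j/t_j$. Since $|\tau(x_k)|\le|\delta_{v_j}(x_k)|\le1$, formula \eqref{data} shows that along $(n_j,t_j)$,
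\begin{equation}\label{rho}
\rho_k\to0\ \text{ if }V(x_k)<v,\qquad\rho_k\to\infty\ \text{ if }V(x_k)>v .
\end{equation}

(a) Let $d=(\alpha,\rho)$. For fixed $m$ we have $d(n_j+m,t_j;v_j)\to S^md$. By Theorem~\ref{limit} and \eqref{recover}, the shifted matrices converge to the matrix $J'$ with
\[
a'_m=\A(S^md),\qquad b'_{m+1}=\B(S^md).
\]
The spectral measure of $J'$ at $e_m$ is \eqref{nu}, with $S^md$ in place of $d$. Its Stieltjes transform equals $-UY=\frac i2|U|^2$ at $x+i0$, which is purely imaginary and nonzero a.e.\ on $\E$. So $J'$ is reflectionless and purely absolutely continuous on $\E$, and
\[
\E\subset\sigma(J')\subset\E\cup\{x_k:0<\rho_k<\infty\}.
\]
By \eqref{rho}, these points $x_k$ have $V(x_k)=v$.

Suppose that $0<\rho_k<\infty$. Multiplication by $B^m$ maps $\HH_{S^md}$ isometrically onto the functions in $\HH_d$ that vanish to order at least $m$ at $\infty$. Hence $\{B^mK_{S^md}\}_{m\ge0}$ is an orthonormal basis of $\HH_d$. By (B), the space $\HH_d$ contains a function $Qw\beta/B_{x_k}$ that is nonzero at $x_k$. Therefore $K_{S^md}(x_k)\ne0$ for some $m$. By \eqref{nu}, the point $x_k$ is then an eigenvalue of $J'$.

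(b) By \eqref{rho}, the sequence $\rho$ tends to the sequence $\rho^v$ that equals $\infty$ where $V(x_k)>v$ and $0$ elsewhere. Multiplication by $\Pi_v$ maps $\HH_{(\alpha/\chi(\Pi_v),0)}$ isometrically onto $\HH_{(\alpha,\rho^v)}$. Thus
\[
K_{(\alpha,\rho^v)}=\Pi_v\,K_{(\alpha/\chi(\Pi_v),0)}\quad\text{for every }\alpha\in\Gamma^* .
\]
Theorem~\ref{main} and the uniform continuity of $\A$ now give
\begin{equation}\label{last}
a_{n_j}(t_j)-\A\bigl(\chi(J^v)/\chi(\eps(n_j,t_j)),\,0\bigr)\to0 .
\end{equation}

Next apply Section~\ref{s3} to $J^v$. This matrix has no eigenvalues in $\R\setminus\E$. Being reflectionless, it satisfies $a_0^2m_+\ol{m_-}=1$ a.e.\ on $\E$, so that $|T|=1$ and $r_\pm=0$. The first equation in \eqref{two} then shows that $U=\phi_+(n,t)$ and $Y=B\phi_-(n,t)/W$ satisfy the hypotheses of Proposition~\ref{march} with $\rho=0$, for every $n$ and $t$. By \eqref{recover},
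\[
a^v_n(t)=\A\bigl(\chi(J^v)/\chi(\eps(n,t)),\,0\bigr).
\]
Together with \eqref{last}, this proves the statement about the $a$'s. The same argument with $\B$ and $n_j-1$ proves the statement about the $b$'s.
\end{proof}

\end{document}
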